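\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Normal subgroups and the pseudo-arc]{Normal subgroups of the homeomorphism group of the pseudo-arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homeomorphism group of the pseudo-arc has exactly one non-trivial proper normal subgroup, the group of homeomorphisms that leave every composant invariant. This subgroup is dense and simple, it coincides with the group of stable homeomorphisms, and the quotient by it is simple. This solves two problems of Brechner. It follows that the homeomorphism group of the pseudo-arc is topologically simple and uniformly perfect. The main tool is a version of the projective homogeneity of the pseudo-arc relative to an arbitrary closed subset.
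\end{abstract}

\subjclass[2020]{54F15, 54H11, 20E32, 03E15}
\keywords{Pseudo-arc, homeomorphism groups, normal subgroups, simple groups}

\maketitle

\section{Introduction}

\subsection{Pseudo-arc}
Throughout, maps are continuous and $I=[0,1]$. An {\em $\eps$-map} on a continuum $X$ is a map of $X$ onto $I$ whose fibres have diameter $<\eps$, and $X$ is {\em chainable} if it has an $\eps$-map for each $\eps>0$. A continuum is {\em hereditarily indecomposable} if any two of its subcontinua are disjoint or nested. By a theorem of Bing \cite{B2}, exactly one non-degenerate continuum has both properties. It is the {\em pseudo-arc} $P$, and it is homogeneous \cite{B1}. The {\em composant} of a point is the union of all proper subcontinua containing it.

Let $H(P)$ be the Polish group of homeomorphisms of $P$. It permutes the composants transitively, so
\[
N(P)=\{g\in H(P)\colon g \text{ maps each composant onto itself}\}
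\]
is a proper normal subgroup. Since composants are dense, $N(P)$ contains all {\em stable} homeomorphisms, that is, products of homeomorphisms each of which is the identity on some non-empty open set. Lewis \cite{L1} constructed non-trivial stable homeomorphisms of $P$. Hence $H(P)$ is not simple, unlike the groups treated by Anderson \cite{A} and the homeomorphism group of the Lelek fan, whose simplicity was proved by Barto\v{s}ov\'a and Kwiatkowska \cite{BK}. Brechner asked whether $N(P)$ is dense in $H(P)$, and she asked for a description of the normal subgroups of $H(P)$; see Problem 71 and the notes after it in the list of continuum theory problems in \cite{Pe}. We solve both problems.

We fix some notation. Let $d$ be a metric on $P$, and let $d_H$ denote the Hausdorff metric, on subsets of $P$ or of $\mathbb{R}$. For $g,h\in H(P)$ put $\|g\|=\max_x d(g(x),x)$ and $[g,h]=ghg^{-1}h^{-1}$. We say that $g$ is {\em supported in} $D$ if it is the identity outside $D$. The supremum norm of a real function is $\|\cdot\|_\infty$. The following facts are standard; see \cite{L2,N}.

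\begin{itemize}
\item[(F1)] Every non-degenerate subcontinuum of $P$ is a pseudo-arc. A pseudo-arc has uncountably many composants, they are pairwise disjoint and dense, and its proper subcontinua are nowhere dense.

\item[(F2)] Fix a Whitney map $\mu$ on the space of subcontinua of $P$: it is continuous, strictly increasing, zero on singletons, and $\mu(P)=1$. We call $\mu(K)$ the {\em size} of $K$. For $x\in P$ and $t\in I$ exactly one subcontinuum $K(x,t)$ of size $t$ contains $x$, and it depends continuously on $(x,t)$. The continua of size $t$, called {\em $t$-cells}, partition $P$. A union of $t$-cells is called {\em $t$-saturated}. A given non-empty open set meets all continua of size sufficiently close to $1$.

\item[(F3)] Every $\eps$-map $q$ on $P$ has a {\em modulus}, a number $\kappa>0$ such that $|q(x)-q(y)|\le\kappa$ implies $d(x,y)<\eps$. Given $f\colon P\to I$ and $\delta>0$, if $\eps$ is small enough, then for every $\eps$-map $q$ there is $\pi\colon I\to I$ with $\|\pi q-f\|_\infty<\delta$.

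\item[(F4)] If $a$ and $r$ lie in different composants of $P$, then for every $\eps$ there is an $\eps$-map $q$ with $q(a)=0$ and $q(r)=1$.

\item[(F5)] (Boundary bumping) Each component of a proper closed subset of a continuum meets the boundary of that subset. (Cut wire theorem) If no subcontinuum of a compact metric space meets both of two closed sets, then a clopen set separates these sets.
\end{itemize}

\subsection{Projective homogeneity}
Irwin and Solecki represented $P$ as a quotient of a projective Fra\"{\i}ss\'e limit and deduced that it is approximately projectively homogeneous. We need their theorem only for maps onto arcs.

\begin{theorem}[Irwin--Solecki, \cite{IS}, Theorem 4.4]\label{IS}
If $f$ and $g$ map $P$ onto the same compact interval and $\delta>0$, then there is $u\in H(P)$ with $\|fu-g\|_\infty<\delta$.
\end{theorem}

Fra\"{\i}ss\'e methods have since been applied to conjugacy classes of $H(P)$. Bice and Malicki \cite{BM} found a dense one, and Po\'or and Solecki \cite{PS} studied diagonal conjugacy classes. To study normal subgroups we need more than approximation, namely homeomorphisms that are prescribed exactly on sets with non-empty interior.

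\subsection{Summary of results}
Our main result is the following.

\begin{theorem}\label{main}
The only normal subgroups of $H(P)$ are $\{{\rm Id}\}$, $N(P)$, and $H(P)$. More precisely:
\begin{enumerate}
\item $N(P)$ is dense in $H(P)$, and it is the group of stable homeomorphisms.
\item If $h\in H(P)$ and $h\ne{\rm Id}$, then every element of $N(P)$ is a product of $16$ conjugates of $h$ and $h^{-1}$ by elements of $N(P)$.
\item If $h\in H(P)\setminus N(P)$, then every element of $H(P)$ is a product of $48$ conjugates of $h$ and $h^{-1}$.
\end{enumerate}
In particular, the groups $N(P)$ and $H(P)/N(P)$ are simple.
\end{theorem}

In Section 2, we prove a relative form of Theorem \ref{IS} (Theorem \ref{ext}). It extends homeomorphisms from arbitrary closed subsets of $P$, subject to a condition on the subcontinua that meet the subset. In Section 3, we prove parts (1), (2), and (3) of Theorem \ref{main}, in this order, and we discuss related results as we go. Some consequences are collected in Corollary \ref{cons}.

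\section{Extending homeomorphisms of the pseudo-arc}

For a non-empty closed set $A\subseteq P$, let $\K(A)$ be the compact space of all subcontinua of $P$ that meet $A$. For $x\in P$, let $\hull_A(x)$ be the smallest member of $\K(A)$ containing $x$. We call continua of this form {\em $A$-hulls}. Every singleton in $\K(A)$ is an $A$-hull. A non-degenerate $K\in\K(A)$ is an $A$-hull if and only if some composant of $K$ misses $A$.

A homeomorphism $\Theta\colon\K(A)\to\K(A')$ is {\em admissible} if $\Theta$ and $\Theta^{-1}$ preserve inclusion and $\Theta$ maps the set of $A$-hulls onto the set of $A'$-hulls. Such a map takes singletons to singletons and $P$ to $P$. Every $n\in H(P)$ induces an admissible map $\K(A)\to\K(n(A))$. The goal of this section is the converse, with control.

\begin{theorem}\label{ext}
Let $\Theta\colon\K(A)\to\K(A')$ be admissible, let $\delta>0$, and let $f,g\colon P\to I$ satisfy
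\begin{equation}\label{match}
d_H\big(g(K),f(\Theta(K))\big)<\delta\quad\text{for all }K\in\K(A).
\end{equation}
Then there is $n\in H(P)$ such that $n(K)=\Theta(K)$ for all $K\in\K(A)$ and $\|fn-g\|_\infty\le4\delta$.
\end{theorem}

Lehner \cite{Leh} proved extension theorems for finite unions of subcontinua. Here $A$ may have interior and may meet every composant.

\subsection{Lifting lemmas}
The first lemma is a form of the separator theorem of Hoehn and Oversteegen \cite{HO}. For the pseudo-arc it follows quickly from Theorem \ref{IS}.

\begin{lemma}\label{section}
Let $F_0,F_1\subseteq P\times[-1,2]$ be disjoint closed sets containing $P\times\{-1\}$ and $P\times\{2\}$, respectively. Then there is a map $s\colon P\to[-1,2]$ whose graph misses $F_0\cup F_1$.
\end{lemma}

\begin{proof}
Take an $\eps$-map $q$ with $\eps$ so small that the images $F_0',F_1'$ of $F_0,F_1$ under $q\times{\rm Id}$ are disjoint. They contain the bottom and the top of the rectangle $I\times[-1,2]$. Hence some path $(\gamma_1,\gamma_2)\colon I\to I\times[-1,2]$ joins the two vertical sides and misses $F_0'\cup F_1'$. (Take the zero set of a generic piecewise linear function that is negative on $F_0'$ and positive on $F_1'$. It meets each vertical side an odd number of times.) Since $\gamma_1$ is onto, Theorem \ref{IS} gives $u\in H(P)$ with $\gamma_1qu$ as close to $q$ as we wish. Put $s=\gamma_2qu$.
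\end{proof}

\begin{lemma}\label{lift}
Let $t<1$, and let $Z\subseteq Y$ be closed $t$-saturated subsets of $P$, where $Z$ may be empty. Let $f\colon Y\to\mathbb{R}$ and $\Pi\colon Y\times I\to\mathbb{R}$ be maps. Suppose that for each $t$-cell $M\subseteq Y$ the function $\Pi(x,\cdot)=\Pi_M$ does not depend on $x\in M$, and that
\[
d_H(\Pi_M(I),f(M))<\delta.
\]
Then every map $s_0\colon Z\to I$ with $|\Pi(x,s_0(x))-f(x)|<\delta$ on $Z$ extends to a map $Y\to I$ satisfying the same inequality on $Y$.
\end{lemma}

\begin{proof}
Extend $\Pi$ to $Y\times[-1,2]$, making it constant in the second variable on $[-1,0]$ and on $[1,2]$. Let $W$ be the compact set where $|\Pi(x,s)-f(x)|\ge\delta$. Choose $0<\eps<1$ so that $(x,s)\notin W$ whenever $x\in Z$ and $|s-s_0(x)|\le\eps$. Define disjoint closed subsets of $P\times[-1,2]$ by
\begin{align*}
E_0&=(P\times\{-1\})\cup\{(x,s)\colon x\in Z,\ s\le s_0(x)-\eps\},\\
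E_1&=(P\times\{2\})\cup\{(x,s)\colon x\in Z,\ s\ge s_0(x)+\eps\}.
\end{align*}

Suppose that a continuum $Q\subseteq W$ meets both $E_0$ and $E_1$. The function $\Pi(x,s)-f(x)$ has constant sign on $Q$; by symmetry, assume that it is $\ge\delta$. If $x$ maximizes $f$ on a $t$-cell $M\subseteq Y$, then $\Pi_M-f(x)<\delta$ everywhere, so $x$ is not in the projection of $Q$ to $P$. This projection therefore contains no $t$-cell, and so it lies in a single $t$-cell $M$. If $M\subseteq Z$, then $Q$ has points below and above the graph of $s_0$, so it meets this graph, which is impossible. Otherwise $M$ misses $Z$, and $Q$ projects onto $[-1,2]$. Then $Q$ contains a point $(x,s)$ at which $\Pi_M(s)$ is minimal. At this point $\Pi_M(s)-f(x)<\delta$, a contradiction.

By the cut wire theorem, $E_0\cup W\cup E_1$ is a union of disjoint closed sets $F_0\supseteq E_0$ and $F_1\supseteq E_1$. Apply Lemma \ref{section}, restrict the resulting map to $Y$, and truncate its values to $I$. We get $s_1\colon Y\to I$ whose graph misses $W$ and such that $|s_1-s_0|<\eps$ on $Z$. Extend $s_0$ to a map $Y\to I$ in any way. For $x$ in a neighbourhood of $Z$, the segment joining $(x,s_0(x))$ to $(x,s_1(x))$ misses $W$. Interpolating between $s_0$ and $s_1$ with a Urysohn function gives the required extension.
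\end{proof}

\begin{lemma}\label{colour}
If $t<\tau$, then there are disjoint closed $t$-saturated sets $R_0,R_1$, each of which meets every $\tau$-cell.
\end{lemma}

\begin{proof}
By compactness, there is $\eps>0$ such that each $\tau$-cell contains two $t$-cells at distance $>\eps$. Take an $\eps$-map $q$ and put $\psi(x)=\max q(K(x,t))$. Then $\psi$ is continuous, constant on $t$-cells, and non-constant on each $\tau$-cell. By compactness again, there is $k$ such that the image of each $\tau$-cell has length at least $2/k$. Let $R_0$ and $R_1$ be the preimages under $\psi$ of the even and of the odd multiples of $1/k$.
\end{proof}

The next proposition is the main step in the proof of Theorem \ref{ext}. Lemma \ref{lift} alone would give a lift that maps each $K$ approximately into $\Lambda(K)$. The difficulty is to make it approximately onto, for all $K$ at once.

\begin{proposition}\label{rel}
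Let $\Lambda$ be a continuous, inclusion preserving map from $\K(A)$ to the space of closed subintervals of $I$. Suppose that $\Lambda$ takes singletons to singletons and that
\begin{equation}\label{union}
\Lambda(K)=\bigcup_{x\in K}\Lambda(\hull_A(x))\quad\text{for all }K\in\K(A).
\end{equation}
Let $f\colon P\to I$ and $\pi\colon I\to I$ satisfy $d_H(\pi(\Lambda(K)),f(K))<\delta$ for all $K\in\K(A)$. Then for every $\eta>0$ there is $\lambda\colon P\to I$ such that $\|\pi\lambda-f\|_\infty<\delta$ and $d_H(\lambda(K),\Lambda(K))<\eta$ for all $K\in\K(A)$.
\end{proposition}

\begin{proof}
By compactness, we can choose $0=t_0<\dots<t_m=1$ so that for every $i<m$:
\begin{itemize}
\item[(a)] $d_H(\Lambda(K),\Lambda(K'))<\eta/2$ if $K\subseteq K'$ are in $\K(A)$ and have sizes in $[t_i,t_{i+1}]$;
\item[(b)] $d_H(\pi(\Lambda(K)),f(M))<\delta$ if $K\in\K(A)$ is a $t_{i+1}$-cell and $M\subseteq K$ is a $t_i$-cell.
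\end{itemize}
Let $A_i$ be the union of the $t_i$-cells that meet $A$. It is closed, $A_0=A$, and $A_m=P$. We construct maps $\lambda_i\colon A_i\to I$, each extending the previous one, such that $|\pi\lambda_i-f|<\delta$ and, for every $t_i$-cell $K\subseteq A_i$,
\begin{equation}\label{ind}
\lambda_i(K)\subseteq\Lambda(K)\quad\text{and}\quad d_H(\lambda_i(K),\Lambda(K))<\eta/2.
\end{equation}
Then $\lambda=\lambda_m$ is as required. Indeed, each $K\in\K(A)$ lies between a $t_i$-cell and a $t_{i+1}$-cell from $\K(A)$, for some $i$, and we can use (a).

Define $\lambda_0$ by $\Lambda(\{x\})=\{\lambda_0(x)\}$. Suppose that $\lambda_i$ has been constructed. Write $t=t_i$, $t'=t_{i+1}$, $Z=A_i$, $Y=A_{i+1}$, and let $\mathcal W$ be the compact family of $t'$-cells contained in $Y$. Let $\zeta\colon I\to I$ be the piecewise linear map with values $0,1,0,1$ at $0,\frac13,\frac23,1$. For $x\in Y$ and $s\in I$, let $F(x,s)$ be the point of $\Lambda(K(x,t'))$ nearest to $\zeta(s)$. By (b), Lemma \ref{lift} applies to $\Pi=\pi F$. Note that
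\[
F\big(x,\tfrac{v}{3}\big)=F\big(x,\tfrac{2+v}{3}\big)=v\quad\text{for }v\in\Lambda(K(x,t')).
\]

First extend $\lambda_i/3$ to $s_1\colon Y\to I$ by Lemma \ref{lift}, and put $\nu(x)=F(x,s_1(x))$. Then $\nu$ extends $\lambda_i$, we have $|\pi\nu-f|<\delta$, and $\nu(K)\subseteq\Lambda(K)$ for $K\in\mathcal W$. Consider the continuous function $e(K)=d_H(\nu(K),\Lambda(K))$ on $\mathcal W$. If $K\subseteq Z$, then by (\ref{union}) the interval $\Lambda(K)$ is the union of the intervals $\Lambda(M)$ over the $t$-cells $M\subseteq K$, so $e(K)<\eta/2$ by (\ref{ind}). By compactness, there are $\eta'<\eta/2$ and $c>0$ such that
\begin{equation}\label{dich}
\text{if }K\in\mathcal W\text{ and }e(K)\ge\eta',\text{ then }\dist(M,Z)>c\text{ for some $t$-cell }M\subseteq K.
\end{equation}

We now correct $\nu$ on the cells where $e$ is large without spoiling it on the others. Choose $0<\sigma<c/2$ so that $d(x,y)<\sigma$ implies $|\nu(x)-\nu(y)|<\eta/2-\eta'$. Choose $\tau\in(t,t')$ so that $d_H(K(x,t),K(x,\tau))<\sigma$ for all $x$. Take $R_0,R_1$ from Lemma \ref{colour}, and put
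\[
S=Z\cup(R_0\cap Y),\qquad E=\{x\in R_1\cap Y\colon\dist(K(x,t),Z)\ge c/2\}.
\]
These sets are disjoint, closed, and $t$-saturated. By Lemma \ref{lift}, the map equal to $\nu/3$ on $S$ and to $(2+\nu)/3$ on $E$ extends to $s_2\colon Y\to I$ so that $\lambda_{i+1}(x)=F(x,s_2(x))$ satisfies $|\pi\lambda_{i+1}-f|<\delta$. We have $\lambda_{i+1}=\nu$ on $S$, so $\lambda_{i+1}$ extends $\lambda_i$.

It remains to check (\ref{ind}) for $K\in\mathcal W$. The inclusion is clear. Suppose that $e(K)\ge\eta'$, and let $M$ be as in (\ref{dich}). The $\tau$-cell containing $M$ lies in $K$, is at distance $>c/2$ from $Z$, and meets $R_1$. So $K$ meets $E$. It also meets $Z$, hence $s_2(K)\supseteq[\frac13,\frac23]$ and $\lambda_{i+1}(K)=\Lambda(K)$. Suppose now that $e(K)<\eta'$. For $x\in K$, the cell $K(x,\tau)$ contains a $t$-cell lying in $R_0$, so $x$ is within $\sigma$ of a point of $K\cap S$. By the choice of $\sigma$, we get $d_H(\lambda_{i+1}(K),\Lambda(K))<\eta/2$.
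\end{proof}

\subsection{The extension theorem and its first consequences}
We finish with a back-and-forth argument in the style of Mioduszewski \cite{M}.

\begin{proof}[Proof of Theorem \ref{ext}]
Call $(g,f,\delta)$ {\em matched} if (\ref{match}) holds, and associate with it the closed relation
\[
R=\{(x,y)\in P^2\colon |g(x)-f(y)|\le4\delta\}.
\]
For $K\in\K(A)$, each point of $K$ is $R$-related to a point of $\Theta(K)$, and conversely.

Let $(g,f,\delta)$ be matched and let $\eps>0$. By (F3), there are an $\eps$-map $g'$ and $\pi\colon I\to I$ with $\|\pi g'-g\|_\infty<\delta$. Choose $\delta'>0$ so that $8\delta'$ is a modulus of $g'$, and so that $|s-s'|\le4\delta'$ implies $|\pi(s)-\pi(s')|\le\delta$. For $L\in\K(A')$ put $\Lambda(L)=g'(\Theta^{-1}(L))$. Since $\Theta^{-1}(L)$ is a union of $A$-hulls and $\Theta$ is admissible, $\Lambda$ satisfies (\ref{union}) for $A'$. Moreover, $d_H(\pi(\Lambda(L)),f(L))<2\delta$. Proposition \ref{rel} gives $f'$ such that $\|\pi f'-f\|_\infty<2\delta$ and $(g',f',\delta')$ is matched. Its relation $R'$ is contained in $R$, and $(x,y),(x',y)\in R'$ implies $d(x,x')<\eps$.

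The same step can be made with the two coordinates interchanged, since $\Theta^{-1}$ is admissible. Alternating the two steps, with $\eps\to0$, we obtain a decreasing sequence of closed relations. By compactness, their intersection relates each point of $K$ to a point of $\Theta(K)$, and conversely, for every $K\in\K(A)$, including $K=P$. The intersection is one-to-one in both directions. Hence it is the graph of a homeomorphism, which is as required.
\end{proof}

Taking $f=g$ to be an $\eps$-map in Theorem \ref{ext}, we get the following.

\begin{corollary}\label{small}
Every admissible map is induced by some $n\in H(P)$. For each $\eps>0$ there is $\delta>0$, independent of $A$ and $\Theta$, such that if $d_H(\Theta(K),K)<\delta$ for all $K\in\K(A)$, then we can have $\|n\|<\eps$.
\end{corollary}

\begin{corollary}\label{fat}
If $w\in H(P)$ satisfies $w(K)=K$ for all $K\in\K(A)$, then $w$ is a limit of homeomorphisms each of which is the identity on a neighbourhood of $A$.
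\end{corollary}

\begin{proof}
Let $q$ be an $\eps$-map with a modulus $4\delta$. If $A'$ is a small closed neighbourhood of $A$, then by (F2) each member of $\K(A')$ is close to a member of $\K(A)$. Hence $d_H(qw(K),q(K))<\delta$ for all $K\in\K(A')$. Apply Theorem \ref{ext} to $g=qw$, $f=q$, and the identity map of $\K(A')$. The resulting $n$ is the identity on $A'$ and is $\eps$-close to $w$.
\end{proof}

\begin{corollary}\label{two}
Let $a,r$ lie in different composants, and let $f,g\colon P\to I$ take the value $0$ at $a$ and the value $1$ at $r$. For every $\delta>0$ there is $v\in H(P)$ that fixes $a$ and $r$ and satisfies $\|fv-g\|_\infty<\delta$.
\end{corollary}

\begin{proof}
The functions $t\mapsto\max f(K(a,t))$ and $t\mapsto\max g(K(a,t))$ are non-decreasing maps of $I$ onto $I$, so they are uniform limits of increasing homeomorphisms. Hence there is an increasing homeomorphism $\theta_a$ of $I$ such that $d_H(g(K(a,t)),f(K(a,\theta_a(t))))<\delta/5$ for all $t$. Choose $\theta_r$ similarly. Every member of $\K(\{a,r\})$ is a hull, so $K(x,t)\mapsto K(x,\theta_x(t))$, for $x\in\{a,r\}$, is admissible. Apply Theorem \ref{ext}.
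\end{proof}

\begin{corollary}\label{squeeze}
Let $C\ne P$ and $C'\subseteq\Int C$ be closed, and let $\eps>0$. There is $v\in H(P)$, supported in $C$, such that all components of $v(C')$ have diameter $<\eps$.
\end{corollary}

\begin{proof}
Put $A=P\setminus\Int C$. We may assume that the closed $\eps$-neighbourhood $A'$ of $A$ misses $C'$. Composing an $\eps$-map with a zigzag map of $I$ with many laps, we obtain $f\colon P\to I$ that maps every continuum of diameter $\ge\eps$ onto $I$. Take $g\colon P\to I$ equal to $f$ on $A'$ and to $0$ on $C'$. If $K\in\K(A)$, then either $K\subseteq A'$ or, by boundary bumping, $K\cap A'$ contains a continuum of diameter $\ge\eps$. In both cases $f(K)=g(K)$. Theorem \ref{ext} gives $v$ equal to the identity on $A$ with $\|fv-g\|_\infty<1$. Then $f<1$ on $v(C')$, so $v$ is as required.
\end{proof}

\section{The homeomorphism group of the pseudo-arc}

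\subsection{Stable homeomorphisms}
In this subsection we prove part (1) of Theorem \ref{main}. It follows from Propositions \ref{char} and \ref{split}.

\begin{proposition}\label{char}
For $g\in H(P)$, the following are equivalent.
\begin{enumerate}
\item $g\in N(P)$.
\item There is $t<1$ such that $g(K)=K$ for all continua $K$ of size $\ge t$.
\item For any $x_1,x_2$ in different composants, we can write $g=n_1n_2$, where $n_i\in H(P)$ is the identity on a neighbourhood of $x_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
(3)$\Rightarrow$(1) holds because composants are dense.

(1)$\Rightarrow$(2). The closed sets $\{x\colon g(x)\in K(x,t)\}$, for rational $t<1$, cover $P$. One of them contains a non-empty open set $O$. If the size of $K$ is close enough to $1$, then $K$ meets $O$ and $g(K\cap O)\subseteq K$. Thus $K$ and $g(K)$ are nested, and $K$ contains a non-empty relatively open subset of $g(K)$. By (F1), $g(K)\subseteq K$. The same argument applies to $g^{-1}$.

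(2)$\Rightarrow$(3). Choose closed neighbourhoods $A_1,A_2$ of $x_1,x_2$ such that no $t$-cell meets both. Then no $t$-cell meets both $A_1$ and $g(A_2)$. So a continuum that meets $A_1$ and one of $A_2$, $g(A_2)$ has size $>t$ and is mapped onto itself by $g$. Put $A=A_1\cup A_2$ and $A'=A_1\cup g(A_2)$. Define $\Theta(K)=K$ for $K\in\K(A_1)$ and $\Theta(K)=g(K)$ for $K\in\K(A_2)$. This is a well defined homeomorphism $\K(A)\to\K(A')$, and it preserves inclusion in both directions.

We check that $K$ is an $A$-hull if and only if $\Theta(K)$ is an $A'$-hull. If $K$ misses $A_2$, then it misses $g(A_2)$, so $K\cap A=K\cap A'$. If $K$ misses $A_1$, then so does $g(K)$, and $g$ maps $K\cap A$ onto $g(K)\cap A'$. If $K$ meets both sets, then $\mu(K)>t$, so $g$ preserves each composant of $K$. Such a composant therefore misses $A$ if and only if it misses $A'$.

By Corollary \ref{small}, some $n_1\in H(P)$ is the identity on $A_1$ and equals $g$ on $A_2$. Put $n_2=n_1^{-1}g$.
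\end{proof}

For $t<1$ and $\eps>0$, let $S(t,\eps)$ be the set of all $n\in H(P)$ such that $\|n\|<\eps$ and $n$ is the identity on a neighbourhood of some $t$-cell. This set is symmetric, it is contained in $N(P)$, and it decreases as $t$ increases.

\begin{proposition}\label{split}
The group $N(P)$ is dense in $H(P)$. Moreover, for all $t<1$ and $\eps>0$, the closure of $S(t,\eps)S(t,\eps)$ is a neighbourhood of the identity.
\end{proposition}

\begin{proof}
Let $g\in H(P)$. Take a $t$-cell $K_2$, and a $t$-cell $K_1$ whose composant contains neither $K_2$ nor $g(K_2)$. Define $\Theta(K)=K$ on $\K(K_1)$ and $\Theta(K)=g(K)$ on $\K(K_2)$; these two families have only $P$ in common. The non-degenerate $(K_1\cup K_2)$-hulls are exactly the continua that properly contain $K_1$ or $K_2$, and likewise for $K_1\cup g(K_2)$. So $\Theta$ is admissible. Let $w\in H(P)$ induce it. By Corollary \ref{fat}, $w$ is a limit of homeomorphisms equal to the identity near $K_1$, and $w^{-1}g$ is a limit of homeomorphisms equal to the identity near $K_2$. Hence $g$ is in the closure of $N(P)$.

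If $\|g\|$ is small enough, then by Corollary \ref{small} we can have $\|w\|<\eps$ and $\|w^{-1}g\|<\eps$. Then both factors are in the closure of $S(t,\eps)$.
\end{proof}

\begin{corollary}\label{move}
If $C\ne P$ is closed and $O\ne\emptyset$ is open, then $n(C)\subseteq O$ for some $n\in N(P)$.
\end{corollary}

\begin{proof}
Take $f,g$ mapping $P$ onto $I$, with $g=0$ on $C$ and $f=1$ outside $O$. By Theorem \ref{IS} and the density of $N(P)$, some $n\in N(P)$ satisfies $\|fn-g\|_\infty<1$.
\end{proof}

\subsection{Simplicity of $\mathbf{N(P)}$}
Here we prove part (2) of Theorem \ref{main}. We use commutators and infinite products, as in Anderson \cite{A} and in the proof for the Lelek fan in \cite{BK}. Those arguments shift a set along a sequence of disjoint sets that become small. An element of $N(P)$ cannot shrink an open set to a point, by Proposition \ref{char}(2). We shrink only the components of the set.

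This is enough because of the following observation. If $g$ is supported in a closed set $C\neq P$, then $g$ fixes the boundary of $C$ pointwise, so by boundary bumping it preserves each component of $C$. In particular, $\|g\|$ is at most the supremum of the diameters of these components.

\begin{lemma}\label{shift}
Let $C_0\ne P$ be closed with non-empty interior. There is $\phi\in N(P)$ such that $\phi(C_0)\subseteq\Int C_0$ and, for $k\ge1$, all components of $\phi^{k+1}(C_0)$ have diameter $<2^{-k}$.
\end{lemma}

\begin{proof}
By Corollary \ref{move}, take $\phi_1\in N(P)$ with $C_1=\phi_1(C_0)\subseteq\Int C_0$. Suppose that we have $\phi_k$ and $C_0,\dots,C_k$ with $\phi_k(C_j)=C_{j+1}\subseteq\Int C_j$ for $j<k$. Then $\phi_k(C_k)\subseteq\Int C_k$. By Corollary \ref{squeeze}, there is $v_k$ supported in $C_k$ such that the components of $C_{k+1}=v_k\phi_k(C_k)$ have diameter $<2^{-k}$. Put $\phi_{k+1}=v_k\phi_k$. Then $\phi_{k+1}(C_j)=C_{j+1}\subseteq\Int C_j$ for $j\le k$.

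For $k\geq3$, the uniform distance from $\phi_{k+1}$ to $\phi_k$ is $\|v_k\|\le2^{-k+1}$. The distance between their inverses is $\|\phi_k^{-1}v_k^{-1}\phi_k\|\le2^{-k+2}$, since this homeomorphism is supported in $C_{k-1}$. So $(\phi_k)$ converges to some $\phi\in H(P)$, and $\phi(C_j)=C_{j+1}$ for all $j$. As $\phi=\phi_1$ outside $C_0$, we have $\phi\in N(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
In this proof, a conjugate means a conjugate by an element of $N(P)$. Fix a non-empty open set $O$ with $h(O)\cap O=\emptyset$.

First, if $f$ and $g$ are supported in a common closed set $C\ne P$, then $[f,g]$ is a product of four conjugates of $h^{\pm1}$. Indeed, by Corollary \ref{move} we may assume that $C\subseteq O$. Then $hf^{-1}h^{-1}$ commutes with $f$ and $g$, so $[f,g]=[[f,h],g]$, and $f,g\in N(P)$.

Next take $C_0$ and $\phi$ as in Lemma \ref{shift}, and a closed set $D\subseteq C_0\setminus\phi(C_0)$ with non-empty interior. Let $z$ be supported in $D$. The homeomorphisms $\phi^kz\phi^{-k}$, $k\ge0$, are supported in the pairwise disjoint sets $\phi^k(D)$, and their norms tend to $0$. Their product is therefore a homeomorphism $w$, supported in $C_0$, and $z=[w,\phi]$. Apply Proposition \ref{char}(3) to two points outside $C_0$, and write $\phi=n_1n_2$. Then
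\[
z=[w,n_1]\cdot n_1[w,n_2]n_1^{-1}.
\]
For each $i$, the maps $w$ and $n_i$ are the identity on a common non-empty open set. So $z$ is a product of eight conjugates of $h^{\pm1}$.

Finally, by Proposition \ref{char} and Corollary \ref{move}, each element of $N(P)$ is a product of two conjugates of homeomorphisms supported in $D$.
\end{proof}

\subsection{Simplicity of $\mathbf{H(P)/N(P)}$}
It remains to prove part (3) of Theorem \ref{main}. By Proposition \ref{char}(2), we can view $N(P)$ as the group of homeomorphisms that move points a bounded distance along subcontinua. Part (3) is thus a counterpart of the theorem of Tent and Ziegler \cite{TZ} that the isometry group of the Urysohn space is simple modulo the bounded isometries.

Arguments with disjoint supports do not reach beyond $N(P)$, since a homeomorphism outside $N(P)$ has nowhere dense fixed point set. Following the strategy of Lascar \cite{La} and Macpherson and Tent \cite{MT}, we show instead that a set of products of conjugates of $h$ is non-meagre. We first find in the normal closure of $h$ a homeomorphism with a large basin of attraction. Its conjugacy class is stable under certain small perturbations, and we show that there are enough of these.

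We say that $f\in H(P)$ has a {\em sink} at $a$ with {\em basin} $B$ if $B$ is an open neighbourhood of $a$, $f(B)=B$, and $f^k\to a$ uniformly on compact subsets of $B$.

\begin{proposition}\label{sink}
Let $h\in H(P)\setminus N(P)$. There are $b_0,b_1\in H(P)$ such that
\[
F=(h^{-1}b_1^{-1}hb_1)(h^{-1}b_0^{-1}hb_0)
\]
has a sink at a point $a$, with a basin that contains the composant of $a$.
\end{proposition}

Fix $a$ such that $a$ and $r=h(a)$ lie in different composants. Let $G$ be the closed subgroup of $H(P)$ fixing $a$ and $r$. For $b\in G$ put $h_b=h^{-1}b^{-1}hb$, and note that $h_b(a)=a$.

\begin{lemma}\label{step}
Let $\U\subseteq G$ be open and non-empty. For every sufficiently small open $O\ni a$ and every $t<1$ sufficiently close to $1$, the following holds. For all open $O'\ni a$ and all $t'<1$, there is $b\in\U$ with
\[
h_b(\overline O)\subseteq O'\quad\text{and}\quad\mu\big(h_b(K(a,t'))\big)<t.
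\]
If $\U=G$, then $O$ can be any open neighbourhood of $a$ whose closure misses $r$.
\end{lemma}

\begin{proof}
Fix $b'\in\U$ and $\eps>0$ such that $b'v\in\U$ whenever $v\in G$ and $\|v\|<\eps$. By (F4), take an $\eps$-map $q$ with $q(a)=0$, $q(r)=1$, and a modulus $3\kappa<1$. Put $U=\{q<\kappa\}$ and $V=\{q>1-\kappa\}$. If $\U=G$, we may take $\eps$ larger than the diameter of $P$ and let $q$ vanish on $\overline O$.

We claim that for all open $U'\ni a$ and $V'\ni r$ there is $v\in G$ with
\begin{equation}\label{push}
\|v\|<\eps,\qquad v(\overline U)\subseteq U',\qquad v^{-1}(\overline V)\subseteq V'.
\end{equation}
Let $\chi_a,\chi_r\colon P\to I$ vanish outside $U\cap U'$ and $V\cap V'$, respectively, with $\chi_a(a)=\chi_r(r)=1$. Put
\[
f=\min(q+\kappa,1)-\kappa\chi_a,\qquad g=\max(q-\kappa,0)+\kappa\chi_r.
\]
Corollary \ref{two} gives $v\in G$ with $\|fv-g\|_\infty<\kappa$. Both functions are within $\kappa$ of $q$, so $\|v\|<\eps$. We have $g=0$ on $\overline U$ and $f\ge\kappa$ outside $U'$. Likewise, $f=1$ on $\overline V$ and $g\le1-\kappa$ outside $V'$. This proves the claim.

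Let $O\subseteq U$, and let $t<1$ be such that all continua of size $\ge t$ meet both $V$ and $h^{-1}(U)$. Put $h'=(b')^{-1}hb'$, so that $h'(a)=r$. Given $O'$ and $t'$, write $K=K(a,t')$. Since $a$ and $r$ are in different composants, we can choose $U'\subseteq(h')^{-1}(V)$ disjoint from $h'(K(a,t))$, and $V'\subseteq h(O')$ disjoint from $K$. Take $v$ as in (\ref{push}) and put $b=b'v$, so that $h_b=h^{-1}v^{-1}h'v$.

Then $h'v(\overline O)\subseteq V$, and hence $h_b(\overline O)\subseteq O'$. Further, $v(K)$ misses $V$, so $v(K)\subseteq K(a,t)$. Therefore $h'v(K)$ misses $U'$, and $h_b(K)$ misses $h^{-1}(U)$. So $\mu(h_b(K))<t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sink}]
We construct $b_0$ and $b_1$ in alternating steps, so that each of them handles every other scale. Fix a complete metric on $G$. We choose non-empty open sets $\U_j\subseteq G$, and pairs $(O_j,t_j)$ for which the conclusion of Lemma \ref{step} holds with $\U=\U_j$.

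Let $\U_0=\U_1=G$. Choose $(O_1,t_1)$ with $r\notin\overline{O_1}$, and then $(O_0,t_0)$ with $O_0\supseteq O_1\cup K(a,t_1)$. Suppose that everything has been chosen up to the index $j+1$. The conditions
\begin{equation}\label{cond}
h_b(\overline{O_j})\subseteq O_{j+1},\qquad\mu\big(h_b(K(a,t_{j+1}))\big)<t_j
\end{equation}
are open in $b$, and some $b\in\U_j$ satisfies them. So we can choose $\U_{j+2}$ of diameter $<2^{-j}$, with closure in $\U_j$, all of whose elements satisfy (\ref{cond}). Then choose $(O_{j+2},t_{j+2})$ with $O_{j+2}\subseteq O_{j+1}$ of diameter $<2^{-j}$ and $t_{j+2}>1-2^{-j}$.

Let $b_0\in\bigcap_k\U_{2k}$, $b_1\in\bigcap_k\U_{2k+1}$, and $F=h_{b_1}h_{b_0}$. By (\ref{cond}), $F(O_{2k})\subseteq O_{2k+2}$ for $k\ge0$. So $F$ has a sink at $a$ with basin $B=\bigcup_kF^{-k}(O_0)$. Also by (\ref{cond}), $F(K(a,t_{2k+1}))\subseteq K(a,t_{2k-1})$ for $k\ge1$. Since $K(a,t_1)\subseteq O_0$, all the continua $K(a,t_{2k+1})$ lie in $B$. Their union is the composant of $a$.
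\end{proof}

The next lemma is the usual stability argument for an attracting fixed point.

\begin{lemma}\label{stab}
Let $f$ have a sink at $a$ with basin $B$. Let $D\subseteq B\setminus\{a\}$ be compact and let $\eps>0$. There is $\eta>0$ such that for each $z$ supported in $D$ with $\|z\|<\eta$ there is $c\in H(P)$ with
\[
zf=cfc^{-1},\qquad\|c\|<\eps,\qquad c(a)=a,\qquad c(B)=B.
\]
\end{lemma}

\begin{proof}
Take a compact neighbourhood $W\subseteq B$ of $a$ such that $f^k(W)$ misses $D$ for all $k\ge0$. Take $m$ such that $f^m(D)\subseteq\Int W$ and the set $E=\{a\}\cup\bigcup_{k\ge m}f^k(D)$ has diameter $<\eps/2$. Put $g=zf$ and
\[
c_k=g^kf^{-k}=z\,(fzf^{-1})\cdots(f^{k-1}zf^{-(k-1)}).
\]
If $\eta$ is small enough, then $\|c_m\|<\eps/2$ and $g^m(D)\subseteq W$. Since $g^k=f^k$ on $W$, both $f^k(D)$ and $g^k(D)$ converge to $\{a\}$.

We have $c_{k+1}=c_k$ outside $f^k(D)$, and $c_{k+1}^{-1}=c_k^{-1}$ outside $g^k(D)$. So near each point of $P\setminus\{a\}$ both sequences $(c_k)$ and $(c_k^{-1})$ are eventually constant. Their limits are mutually inverse homeomorphisms of $P\setminus\{a\}$. The first of them extends to $c\in H(P)$ with $c(a)=a$. From $gc_k=c_{k+1}f$ we get $gc=cf$. Finally, $c$ is supported in $B$, and $c_m^{-1}c$ is supported in $E$, so $\|c\|<\eps$.
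\end{proof}

In Lemma \ref{stab}, $\eta$ depends on $D$, whereas the supports of elements of $S(t,\delta)$ come arbitrarily close to $a$ and to the complement of $B$. The following lemma removes this obstacle. The order of the quantifiers is essential: $D$ is chosen before $\eta$.

\begin{lemma}\label{compress}
Let $\Omega\subseteq P$ be an open set containing continua of size arbitrarily close to $1$, and let $\eps>0$. There are a compact $D\subseteq\Omega$ and $t<1$ with the following property. For every $\eta>0$ there is $\delta>0$ such that for every $n\in S(t,\delta)$ there is $u\in H(P)$ for which $\|u\|<\eps$, $unu^{-1}$ is supported in $D$, and $\|unu^{-1}\|<\eta$.
\end{lemma}

\begin{proof}
Let $p$ be an $\eps$-map with a modulus $4\gamma<1$. Choose $0<t<1$ so that $d_H(p(K),I)<\gamma$ for all continua $K$ of size $\ge t$. Fix such a continuum $K_0\subseteq\Omega$ and a compact neighbourhood $D\subseteq\Omega$ of $K_0$.

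Let $\eta$ be given. We may assume that $D$ contains the $\eta$-neighbourhood of $K_0$. By (F3), take an $\eta$-map $q$ and $\pi\colon I\to I$ with $\|\pi q-p\|_\infty<\gamma$. Choose $\kappa>0$ so that $3\kappa$ is a modulus of $q$, and so that $|s-s'|<\kappa$ implies $|\pi(s)-\pi(s')|<\gamma$. For every $t$-cell $M$, both $\pi(q(K_0))$ and $\pi(I)$ are at Hausdorff distance $<2\gamma$ from $p(M)$. Apply Lemma \ref{lift} with $Y=P$, $Z=\emptyset$, and the interval $q(K_0)$ in place of $I$. We get
\[
\rho\colon P\to q(K_0)\quad\text{with}\quad\|\pi\rho-p\|_\infty<2\gamma.
\]
Choose $\delta$ so that $d(x,y)<\delta$ implies $|\rho(x)-\rho(y)|<\kappa$.

Let $n\in S(t,\delta)$ be the identity on an open set $T$ containing a $t$-cell $K$. The increasing affine map of $\pi(I)$ onto $p(K)$ moves points by less than $\gamma$. Hence Theorem \ref{IS}, applied to the pseudo-arc $K$, gives a map $\lambda_K$ of $K$ onto $I$ with $|\pi\lambda_K-p|<2\gamma$ on $K$. The union $Z'$ of the $t$-cells that meet $P\setminus T$ is closed and misses $K$. By Lemma \ref{lift}, there is $\lambda\colon P\to I$ equal to $\lambda_K$ on $K$ and to $\rho$ on $Z'$, with $\|\pi\lambda-p\|_\infty<2\gamma$. Since $\lambda$ is onto, Theorem \ref{IS} gives $u\in H(P)$ with $\|qu-\lambda\|_\infty<\kappa$.

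We have $\|pu-p\|_\infty<4\gamma$, so $\|u\|<\eps$. Let $x\notin T$. Then $q(u(x))$ is within $\kappa$ of $\rho(x)\in q(K_0)$, so $u(x)\in D$. Also $n(x)\notin T$, so
\[
|q(un(x))-q(u(x))|<2\kappa+|\rho(n(x))-\rho(x)|<3\kappa.
\]
Thus $d(un(x),u(x))<\eta$. As $n$ is the identity on $T$, the proof is complete.
\end{proof}

From now on, let $F$, $a$, and $B$ be as in Proposition \ref{sink}, and put $\Omega=B\setminus\{a\}$. If $t<1$, and $y$ is near $a$ but in another composant, then $K(y,t)\subseteq\Omega$. So Lemma \ref{compress} applies to $\Omega$.

Let $\X$ be the set of all $c\in H(P)$ such that $c(a)=a$, $c(B)=B$, and $[c,F]$ is supported in a compact subset of $\Omega$. It contains the identity. Consider the Polish space $\Y=H(P)\times\overline\X$ and the map
\[
\Phi\colon\Y\to H(P),\qquad\Phi(b,c)=b[c,F]b^{-1}.
\]

\begin{lemma}\label{open}
Let $\U$ be a neighbourhood in $\Y$ of a point $(b,c)\in H(P)\times\X$. Then $\Phi(\U)\supseteq\Phi(b,c)S(t,\delta)$ for some $t<1$ and $\delta>0$.
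\end{lemma}

\begin{proof}
We have $\Phi(bb',c')=b\Phi(b',c')b^{-1}$, and every set $bS(t,\delta)b^{-1}$ contains some $S(t',\delta')$. So we may assume that $b={\rm Id}$. Put $z=[c,F]$. The homeomorphism $zF=cFc^{-1}$ has a sink at $a$ with basin $B$. Let $D_0\subseteq\Omega$ be a compact neighbourhood of a compact set in which $z$ is supported.

If $\|w\|$ is small, then $wzw^{-1}$ and $[w,z]$ are supported in $D_0$, and $\|[w,z]\|$ is small. By Lemma \ref{stab} applied to $zF$, we can then write
\begin{equation}\label{absorb}
wzw^{-1}F=[w,z]zF=(c_wc)F(c_wc)^{-1},
\end{equation}
where $c_w$ fixes $a$, preserves $B$, and tends to the identity as $w$ does. Choose $\eps>0$ so small that whenever $\|u\|,\|v\|<\eps$ and $w=v^{-1}u$, the following hold: $uzu^{-1}$ is supported in $D_0$, $c_w$ is defined, and $(u^{-1},vc_wc)\in\U$ provided that $vc_wc\in\X$.

Take $D$ and $t$ from Lemma \ref{compress} for this $\eps$. Take $\eta$ from Lemma \ref{stab} for $F$, $D$, and $\eps$. Then take $\delta$ from Lemma \ref{compress} for this $\eta$. Let $n\in S(t,\delta)$. The two lemmas give $u$ and $v$ with $\|u\|,\|v\|<\eps$ such that $unu^{-1}$ is supported in $D$, $v$ fixes $a$ and preserves $B$, and
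\[
unu^{-1}F=vFv^{-1}.
\]
Put $w=v^{-1}u$ and $c'=vc_wc$. By (\ref{absorb}),
\[
c'F(c')^{-1}=v(wzw^{-1}F)v^{-1}=uzu^{-1}\,vFv^{-1}=uznu^{-1}F.
\]
So $[c',F]=uznu^{-1}$, which is supported in $D_0\cup D$. Hence $c'\in\X$, $(u^{-1},c')\in\U$, and $\Phi(u^{-1},c')=zn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Define $\Psi\colon\Y^2\to H(P)$ by $\Psi(y_1,y_2)=\Phi(y_1)\Phi(y_2)^{-1}$. Let $\U_1,\U_2\subseteq\Y$ be open and non-empty. Each of them meets $H(P)\times\X$, so by Lemma \ref{open} the set $\Psi(\U_1\times\U_2)$ contains a set of the form
\[
z_1\,S(t,\delta)S(t,\delta)\,z_2^{-1}.
\]
By Proposition \ref{split}, this set is somewhere dense. Consequently, preimages under $\Psi$ of closed nowhere dense sets are nowhere dense. By the Baire category theorem, $\Sigma=\Psi(\Y^2)$ is non-meagre.

The set $\Sigma$ is analytic, so it has the Baire property, and by Pettis' theorem $\Sigma\Sigma^{-1}$ is a neighbourhood of the identity (see \cite{K}, (21.6) and (9.9)). As $N(P)$ is dense, we get $H(P)=N(P)\,\Sigma\Sigma^{-1}$. Each element of $\Sigma$ is a product of four conjugates of $F^{\pm1}$, hence of $16$ conjugates of $h^{\pm1}$. Together with part (2), this gives $48$ conjugates.
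\end{proof}

By part (2), every non-trivial normal subgroup of $H(P)$ contains $N(P)$. By part (3), a normal subgroup that properly contains $N(P)$ equals $H(P)$. This completes the proof of Theorem \ref{main}.

\begin{corollary}\label{cons}
The group $H(P)$ is topologically simple and has no proper subgroup of finite index. Each of its elements is a product of $48$ commutators, and every conjugation invariant norm on it is bounded.
\end{corollary}

\begin{proof}
The first sentence holds because $N(P)$ is dense and has infinite index. The homeomorphism $F$ from Proposition \ref{sink} shrinks every proper subcontinuum through $a$, so $F\notin N(P)$ by Proposition \ref{char}. Hence one of the commutators $h_{b_0},h_{b_1}$ lies outside $N(P)$. Applying Theorem \ref{main}(3) to it proves the second sentence.
\end{proof}

\end{document}
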